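# Stable shock formation for symmetric hyperbolic systems without symmetry or smallness assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Speck, Holzegel, Luk, and Wong proved that shock formation for small-amplitude simple plane waves of quasilinear wave equations in two spatial dimensions survives non-symmetric perturbations in $H^{19}$. We prove stability for every quasilinear symmetric hyperbolic system, in every dimension $d\ge2$, and for every smooth shock of a simple fastest or slowest characteristic family. The background solution need not be symmetric, small, or non-degenerate. The perturbation need only be small in $H^{\lfloor d/2\rfloor+3}$, which is $H^4$ when $d=2,3$. For the other simple families, we prove stability in a higher Sobolev norm, provided that the characteristics which focus first form a set of measure zero. An example shows that this proviso cannot be dropped.

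## 1. Introduction

The works of Lax [L] and John [Jo] explain how genuinely nonlinear hyperbolic systems break down in one spatial dimension: the characteristics of one family focus, and the gradient of a bounded solution becomes infinite. In [SHLW], Speck, Holzegel, Luk, and Wong showed that this mechanism persists without symmetry for
$$\Box_{g(\Psi)}\Psi=0\qquad\text{and}\qquad (g^{-1})^{\alpha\beta}(\partial\Phi)\,\partial_\alpha\partial_\beta\Phi=0\tag{1.1}$$
on $\mathbb R\times\mathbb T$, for data close to those of a simple plane wave of small amplitude.

Here we study the general system
$$A^0(U)\,\partial_tU+\sum_{i=1}^dA^i(U)\,\partial_{x^i}U=F(U),\qquad U|_{t=0}=U_0,\tag{1.2}$$
on $\Sigma=\mathbb R\times\mathbb T^{d-1}$ or $\Sigma=\mathbb R^d$, with $d\geq2$. The unknown takes values in an open set $\mathcal O\ni0$. The matrices $A^\alpha$ are smooth and symmetric, $A^0$ is positive definite, and $F$ is smooth with $F(0)=0$. Both equations in (1.1) can be put in this form (Appendix A), as can the compressible Euler equations and ideal magnetohydrodynamics (MHD).

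### 1.1. Summary of the main results

Fix a simple characteristic family. We call it *extremal* if its speed is the largest or the smallest one. We write its characteristic hypersurfaces as $x^1=\phi(t,u,x^2,\dots,x^d)$ and set $\mu=\partial_u\phi$. A solution forms a *shock* at time $T$ if it stays regular in the coordinates $(t,u,x^2,\dots,x^d)$ while $\mu$ reaches zero at time $T$, with $\partial_t\mu<0$ at its zeros (Definition 2.1). The full statement of our results is Theorem 7.1.

> **Rough statement of the main results.** Let $\bar U$ be any solution of (1.2) that forms a smooth shock at time $\bar T$.
>
> **I.** If the family is extremal, then every solution whose data are $\epsilon$-close to those of $\bar U$ in $H^{\lfloor d/2\rfloor+3}$ forms a shock at a time $\bar T+O(\epsilon)$.
>
> **II.** For any simple family, the shock is stable in a sufficiently high Sobolev norm if the values of $u$ at which $\bar\mu$ vanishes form a set of measure zero.
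>
> **III.** Without the measure condition, II is false.

**Remark 1.1 (Consequences for the wave equations).** For $\Box_{g(\Psi)}\Psi=0$, every breaking simple plane wave is stable, whatever its amplitude, in every dimension (Corollary A.2). For $d=2,3$ the topology is $H^4\times H^3$, compared with $H^{19}\times H^{18}$ in [SHLW]. The removal of the amplitude restriction was anticipated, but not proved, in [SHLW].

**Remark 1.2 (Other equations).** Part I applies to the sound waves of the Euler equations, with vorticity and entropy. It also applies to fast magnetosonic waves, and Part II applies to slow ones, wherever these speeds are simple.

**Remark 1.3 (What we do not prove).** We stop at the first singular time and work on whole time slices. We do not treat the characteristic subregions considered in [SHLW], or the maximal development. We measure perturbations of a fixed background in an isotropic norm, whereas the size assumptions of [SHLW] are anisotropic. The order $\lfloor d/2\rfloor+3$ is one more than the least integer order in the classical local theory. We do not know whether it is optimal.

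### 1.2. Overview of the analysis

We differentiate the equations with all geometric coordinate derivatives and pass to Alinhac's good unknown, which avoids any loss of derivatives. Near the shock, the commutators are as large as the main terms, and their coefficients grow with the number of derivatives. Two observations allow us to control them.

First, the component of the commutator along the shock-forming eigenvector $r$ is harmless, by an exact constraint (Lemma 3.2). Second, the components transversal to $r$ cross the characteristics, so a weight in $u$ yields an arbitrarily large coercive term for them. Only one critical term remains, and its coefficient is exactly $1$. The time weight $(T-t)^{1+2\delta}$ absorbs it for every $\delta>0$, at every order. Thus no long descent scheme is needed.

For a non-extremal family, waves cross the characteristics in both directions. The weight must then be a matrix, which costs one derivative in the directions $x^2,\dots,x^d$. We recover that derivative by interpolating with a crude estimate of very high order (Section 6).

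### 1.3. Comparison with previous work

Shock formation without symmetry was first proved by Alinhac [A99] and Christodoulou [C] for small solutions of quasilinear wave equations. After [SHLW], Luk and Speck [LS1, LS2] treated Euler flow with vorticity and entropy near small-amplitude simple waves, in high-order Sobolev spaces. Buckmaster, Shkoller, and Vicol [BSV] constructed stable non-degenerate point shocks.

Abbrescia and Speck [AS] and Shkoller and Vicol [SV] continued Euler solutions beyond the first singular time under convexity assumptions. The $H^7$ result of [SV] is the lowest regularity we know of for a shock formation theorem of this kind without symmetry. The recent works [KWYY, ASY] concern the long-time behavior of small Euler solutions, which we do not address.

Speck [S1, S2] treated multi-speed systems whose principal parts are coupled in special ways, and noted in [S1] that general coupling would need new ideas. An, Chen, and Yin [ACY] used plane symmetric shocks in elasticity and MHD to prove ill-posedness. We know of no earlier stability theorem for general systems (1.2), or for general backgrounds.

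Several of our tools come from these works.

- The graph coordinates and the good unknown are due to Alinhac [A89, A95].
- The use of the sign of $\partial_t\mu$ to obtain coercivity is due to Christodoulou [C].
- Slower waves are controlled by their flux across the fastest characteristics in [S1].
- Time derivatives, and weights that vanish on the future boundary, are used in [SV].
- Damping at high order followed by interpolation appears in [BSV].
- Our counterexample is a version of the reflection mechanism of Jenssen [Je] and Jenssen–Young [JY].

## 2. Geometric setup

### 2.1. Notational conventions

We write $y=(x^2,\dots,x^d)$. The index $j$ ranges over $2,\dots,d$, the index $a$ over $t,2,\dots,d$, and the indices $i,b$ over $t,u,2,\dots,d$. Repeated indices are summed, and $A^t:=A^0$.

The symbol $\partial$ denotes derivatives in the coordinates $(t,u,y)$, **including time derivatives**, and $\nabla$ denotes spatial ones. The norm $\|\cdot\|$ is that of $L^2(du\,dy)$ at fixed time. We set
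$$\|\partial^mf\|=\sum_{|\alpha|=m}\|\partial^\alpha f\|,\qquad |f|_m=\sum_{l\le m}\|\partial^lf\|.$$

### 2.2. The equations in geometric coordinates

Let $\lambda(U,p)$ be a simple eigenvalue of $A^1(U)-p_jA^j(U)$ relative to $A^0(U)$. We assume that $\lambda$ is smooth on an open set $\mathcal V\subset\mathcal O\times\mathbb R^{d-1}$ containing $(0,0)$, and that it has a smooth eigenvector $r$ with $r\cdot A^0r=1$. After a Galilean change of $x^1$, we may assume $\lambda(0,0)=0$.

The geometric coordinates are defined by $x^1=\phi(t,u,y)$, where
$$\partial_t\phi=\lambda(U,\nabla_y\phi),\qquad\phi|_{t=0}=\phi_0.\tag{2.1}$$
Here $\phi_0$ is fixed, with $\phi_0-u\in H^\infty$ and $\inf\partial_u\phi_0>0$. From now on, $U$ is a function of $(t,u,y)$. We set
$$\psi=\phi-u,\qquad Y=(U,\partial\psi),\qquad\mu=\partial_u\phi,\qquad W=\partial_uU,\qquad G=W/\mu.$$
Thus $G$ is the Cartesian derivative $\partial_{x^1}U$. While $\mu>0$, equation (1.2) is equivalent to
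$$\mathcal PU=\mu F(U),\qquad\mathcal P:=\mu A^a\partial_a+M\partial_u,\qquad M:=A^1-(\partial_a\phi)A^a.\tag{2.2}$$
By (2.1), the kernel of $M$ is spanned by $r=r(U,\nabla_y\phi)$. The family is extremal when $M\geq0$ throughout $\mathcal V$ or $M\le0$ throughout $\mathcal V$.

### 2.3. Basic identities

In this subsection, constants depend on the $C^1$ norm of $Y$ and on a compact subset of $\mathcal V$ containing the range of $(U,\nabla_y\phi)$. For a vector $V$, define
$$V^\perp=V-(r\cdot A^0V)r,\qquad M'[V]=dA^1[V]-(\partial_a\phi)\,dA^a[V],$$
$$\mathcal CV=M'[V]W+\mu\big(dA^a[V]\,\partial_aU-dF[V]\big).$$
Since $\lambda$ is simple, $|MV|\approx|V^\perp|$ and $\lambda_U[V]=r\cdot M'[V]r$. With $L:=\partial_t-\lambda_{p_j}\partial_j$, the $u$-derivative of (2.1) reads
$$L\mu=\lambda_U[W].\tag{2.3}$$
Equation (2.2) says that $MG=F-A^a\partial_aU$. Hence
$$|G^\perp|\lesssim1,\qquad|W^\perp|\lesssim\mu,\qquad r\cdot(A^a\partial_aU-F)=0.\tag{2.4}$$
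Differentiating (1.2) in $x^1$ and multiplying by $\mu$ gives
$$(\mathcal P+\mathcal C)G=0.\tag{2.5}$$
The second derivatives of $\phi$ cancel in $\partial_a(\mu A^a)+\partial_uM=M'[W]+\mu\,dA^a[\partial_aU]$. Together with (2.3) and (2.4), this yields
$$r\cdot\big(\partial_a(\mu A^a)+\partial_uM\big)r=L\mu+O(\mu),\qquad r\cdot\mathcal Cr=L\mu+O(\mu).\tag{2.6}$$
Finally, if $Q$ is a $C^1$ symmetric matrix with $Qr\equiv0$, then $r\cdot(\partial Q)r=0$, and therefore
$$|V\cdot(\partial Q)V|\lesssim\|Q\|_{C^1}|V||V^\perp|.\tag{2.7}$$

### 2.4. Shocks and the local theory

**Definition 2.1 (Shocks).** Let $k\ge1$. A solution $(U,\phi)$ on $[0,T)\times\Sigma$ with $\mu>0$ *forms a $C^k$ shock at time $T$* if the following hold.

1. $(U,\nabla_y\phi)$ stays in a compact subset of $\mathcal V$.
2. $Y$ extends to $[0,T]\times\Sigma$ with bounded continuous derivatives up to order $k$, and $Y(T,\cdot)\to0$ at infinity.
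3. The set $\mathcal Z=\{\mu(T,\cdot)=0\}$ is non-empty, and $\partial_t\mu<0$ on $\mathcal Z$.

The shock is *smooth* if $\sup_{t<T}|Y(t)|_m<\infty$ for every $m$. It is *thin* if the projection of $\mathcal Z$ onto the $u$-axis has Lebesgue measure zero.

The set $\mathcal Z$ is compact. On it $\nabla\mu=0$, so $L\mu=\partial_t\mu<0$, and $W\ne0$ by (2.3). Thus $U$ stays bounded, while $\partial_{x^1}U=W/\mu$ blows up like $1/\mu$ precisely on $\mathcal Z$. In particular, $T$ is the classical lifespan.

**Lemma 2.2 (Local theory).** *Let $n>d/2+2$ be an integer. Let $U_0\in H^n$, and suppose that $(U,\nabla_y\phi)|_{t=0}$ has range in a compact subset of $\mathcal V$.*

*(a) There is a unique maximal solution on some $[0,T_*)$ with $\mu>0$ and $\partial_t^l(U,\psi)\in C([0,T_*);H^{n-l})$ for $l\le n$. If $T_*<\infty$, if $Y$ is bounded in $C^1$, and if $(U,\nabla_y\phi)$ stays in a compact subset of $\mathcal V$, then $\inf\mu=0$.*

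*(b) Let $(\bar U,\bar\phi)$ be an $H^\infty$ solution on $[0,t_0]$. If $\epsilon=\|U_0-\bar U_0\|_{H^n}$ is small, then $T_*>t_0$ and $|(U-\bar U,\phi-\bar\phi)|_n\le C\epsilon$ on $[0,t_0]$.*

*Proof.* We use the classical theorem of [K, M]. A symmetric hyperbolic system with data in $H^s$, $s>d/2+1$, has a unique local solution in $C_tH^s$. This solution persists as long as it remains uniformly Lipschitz and in a compact subset of the state space.

Apply the theorem to (1.2) with $s=n$. As a function of the Cartesian coordinates, $u$ solves $\partial_tu+\mathsf H(U,\nabla u)=0$, where $\mathsf H(U,\xi)=\xi_1\lambda(U,-\xi'/\xi_1)$ for $\xi=(\xi_1,\xi')$. Hence $\xi=\nabla u$ solves
$$\partial_t\xi+\mathsf H_\xi\cdot\nabla\xi=-\mathsf H_U\nabla U.$$
This system has scalar principal part and a source in $C_tH^{n-1}$, so the theorem applies to $\xi-e_1$ with $s=n-1$. While $\inf\mu>0$, the change of variables preserves $H^n$ and Lipschitz bounds. Time derivatives are read off from the equations. This proves (a). Part (b) follows from the usual energy estimate for the difference of two solutions, which loses no derivative because the barred solution is smooth. ∎

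## 3. The structure of the commuted equations

Fix a solution $(U,\phi)$ and an order $n\ge3$. Write $\mathcal P=\mathbb A^b(Y)\partial_b$. Let $(\hat U,\hat\phi)$ be a pair with the regularity in Lemma 2.2. It will be either $(U,\psi)$ or a difference of two solutions. For $|\alpha|=n$, define
$$V_\alpha=\partial^\alpha\hat U-(\partial^\alpha\hat\phi)G,\qquad q_\alpha=\frac{\partial^\alpha\hat\phi}{\mu},\qquad S_\alpha=\sum_i\alpha_i\,(\partial_i\mathbb A^b)\,\partial_b\partial^{\alpha-e_i}\hat U,$$
and let $\Theta^2=\sum_{|\alpha|=n}(|V_\alpha|^2+q_\alpha^2)$. By (2.4),
$$\partial^\alpha\hat U=V_\alpha+q_\alpha W,\qquad(\partial^\alpha\hat U)^\perp=V_\alpha^\perp+O(\mu|q_\alpha|).\tag{3.1}$$
For $|\alpha|=n$ and $|\beta|=n-1$, define the errors
$$E^1_\alpha=(\mathcal P+\mathcal C)V_\alpha+S_\alpha,\qquad E^2_\alpha=\mu Lq_\alpha-\lambda_U[V_\alpha],\qquad E^3_\beta=r\cdot A^a\partial_a\partial^\beta\hat U.\tag{3.2}$$
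Let $R$ be the sum of their absolute values.

A *remainder monomial* is a product $f(Y)\prod_l\partial^{\beta_l}Y$ of derivatives of components of $Y$, with $f$ smooth, such that
$$1\le|\beta_l|\le n-1,\qquad\sum_l|\beta_l|\le n+1.$$
When the sum equals $n+1$, we also require that one factor be a derivative of $U$. We call $\sum_l\beta_l$ the *total multi-index*.

**Lemma 3.1 (The commuted equations).** *For every pair,*
$$E^1_\alpha=(\mathcal P+\mathcal C)\partial^\alpha\hat U+(\partial_u\partial^\alpha\hat\phi)(A^a\partial_aU-F)-(\partial_a\partial^\alpha\hat\phi)A^aW+S_\alpha,\tag{3.3}$$
$$E^2_\alpha=L\partial^\alpha\hat\phi-\lambda_U[\partial^\alpha\hat U].\tag{3.4}$$
*If $(\hat U,\hat\phi)=(U,\psi)$, then $E^1_\alpha,E^2_\alpha,E^3_\beta$ and $E^4_\beta:=\mathcal P\partial^\beta U$ are sums of remainder monomials. The total multi-indices are $\alpha$ or $\alpha+e_b$ in $E^1_\alpha$ and $E^2_\alpha$, and $\beta$ or $\beta+e_b$ in $E^3_\beta$ and $E^4_\beta$.*

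*Proof.* Put $\dot\phi=\partial^\alpha\hat\phi$. By (2.5) and $MG=F-A^a\partial_aU$,
$$(\mathcal P+\mathcal C)(\dot\phi G)=(\partial_a\dot\phi)\,\mu A^aG+(\partial_u\dot\phi)MG=(\partial_a\dot\phi)A^aW-(\partial_u\dot\phi)(A^a\partial_aU-F).$$
This gives (3.3). Identity (3.4) follows from (2.3) and (3.1).

Now apply $\partial^\alpha$ to $\mathbb A^b(Y)\partial_bU-\mu F(U)=0$. The terms containing $\partial^\alpha\partial U$ or $\partial^\alpha Y$ make up the linearization, which is the right side of (3.3) without $S_\alpha$. The terms with exactly one derivative on $\mathbb A^b$ make up $S_\alpha$. All other terms are remainder monomials. The claims for $E^2_\alpha$, $E^3_\beta$, and $E^4_\beta$ follow in the same way from (2.1), the last identity in (2.4), and (2.2). ∎

**Lemma 3.2 (The commutator is harmless along $r$).** *With $|V^\perp|:=\sum_{|\alpha|=n}|V_\alpha^\perp|$, we have*
$$|S_\alpha|\lesssim\Theta,\qquad|r\cdot S_\alpha|\lesssim|V^\perp|+\mu\Theta+R.$$

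*Proof.* The first bound follows from (3.1). Since $Mr=0$, we have $(\partial_iM)r=-M\partial_ir$. Hence
$$r\cdot S_\alpha=\sum_i\alpha_i\Big\{(\partial_i\mu)E^3_{\alpha-e_i}+\mu\,r\cdot(\partial_iA^a)\partial_a\partial^{\alpha-e_i}\hat U-\partial_ir\cdot M\partial_u\partial^{\alpha-e_i}\hat U\Big\}.$$
Now use (3.1). ∎

## 4. Norms, bootstrap assumptions, and preliminary estimates

### 4.1. Assumptions and norms

Fix $t_0<T_b<T_*$, and set
$$\ell=T_b-t_0\le1,\qquad\tau=T_b-t.$$
Time integrals are over $[t_0,T_b]$. We use the following assumptions on $[t_0,T_b]\times\Sigma$.

- **(A1)** $(U,\nabla_y\phi)$ lies in a compact set $\mathcal K\subset\mathcal V$, and $\|Y\|_{C^{1,1/8}}\le\Lambda$.
- **(A2)** $L\mu\le-\kappa$ wherever $\mu\le\kappa$, for some $\kappa\in(0,1]$.
- **(A3)** $\mu\ge\kappa'>0$ for $u$ outside a bounded open set $\mathcal I\subset\mathbb R$.

No constant below depends on $t_0$ or $T_b$. For $0<\delta\le1/8$ and a pair $(\hat U,\hat\phi)$, put $\hat Y=(\hat U,\partial\hat\phi)$ and
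$$\mathcal N=\sup_t\tau^\delta|\hat Y|_{n-1}+\Big(\int\tau^{1+2\delta}\|\partial^n\hat U\|^2dt\Big)^{1/2},\qquad\mathbb E=\iint\tau^{2\delta}\mu\,\Theta^2,$$
$$\mathcal D=|\hat Y(t_0)|_{n-1}+\|\partial^n\hat U(t_0)\|,\qquad\mathcal R^2=\int\tau\|R\|^2dt.$$

### 4.2. Sharp estimates for $\mu$

**Lemma 4.1.** *Under (A1) and (A2),*
$$\mu\ge\kappa\tau,\qquad L\mu\le C\mu,\qquad\max\{-L\mu,\,-\partial_t\mu\}\le(1+C\tau^{1/8})\frac\mu\tau.$$

*Proof.* Follow an integral curve of $L$ up to time $T_b$. Once $\mu\le\kappa$, it decreases at a rate of at least $\kappa$, and it is still positive at time $T_b$. This proves the first bound. The second follows from (A1) and (A2). By (A1), $L\mu$ is Hölder continuous along the curve, so $0\le\mu+\tau L\mu+C\tau^{9/8}$. Divide by $\tau$ and use $\mu/\tau\ge\kappa$. For $\partial_t\mu$, argue in the same way along the lines of constant $(u,y)$. ∎

### 4.3. Hölder bounds and product estimates

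In the next two lemmas, $n\ge\lfloor d/2\rfloor+3$ and $k=n-\lfloor d/2\rfloor-2$.

**Lemma 4.2 (Uniform Hölder bounds).** *For $l\le k$ and $s,t\in[t_0,T_b]$,*
$$\|\partial^l\hat Y(t)-\partial^l\hat Y(s)\|_{H^{n-5/4-l}}\lesssim\mathcal N\,|t-s|^{1/8}.$$
*Consequently, $\|\hat Y\|_{C^{k,1/8}([t_0,T_b]\times\Sigma)}+\sup_t\|\hat Y\|\lesssim\mathcal D+\mathcal N$.*

*Proof.* Suppose first that $0<t-s\le\tau(t)$. The difference is $O(\mathcal N\tau(t)^{-\delta})$ in $H^{n-1-l}$ and $O(\mathcal N(t-s)\tau(t)^{-\delta})$ in $H^{n-2-l}$. By interpolation, it is $O(\mathcal N(t-s)^{1/4-\delta})$ in $H^{n-5/4-l}$. For general $s<t$, sum this bound over consecutive points $t-2^{-\nu}(t-s)$, $\nu\ge0$. Finally, $n-5/4-k\ge d/2+1/4$, so Sobolev embedding gives the last claim. ∎

**Lemma 4.3 (The errors are small).** *Let $\delta=1/(8n+16)$. Assume (A1) and $\mathcal N[U,\psi]\le1$. Then*
$$\mathcal R[U,\psi]\lesssim\ell^{1/8}.$$
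*Suppose also that $(\bar U,\bar\phi)$ forms a smooth shock at a time $\bar T>T_b$, and that $(\bar U,\nabla_y\bar\phi)\in\mathcal K$. Then, with a constant that also depends on $(\bar U,\bar\phi)$,*
$$\mathcal R[U-\bar U,\phi-\bar\phi]\lesssim\ell^{1/8}\,\mathcal N[U-\bar U,\phi-\bar\phi].$$

*Proof.* Let $\sigma=n-9/4>d/2$. We use the standard product rule: if $k_l\ge0$ and $\sum k_l\le\sigma$, then $\prod_lH^{\sigma-k_l}\subset L^2$.

For any pair, $\partial^\beta\hat Y$ has $H^{n-1-|\beta|}$ norm at most $\tau^{-\delta}\mathcal N$. By interpolation, $\partial^\beta\hat U$ has $H^{n-1/4-|\beta|}$ norm at most $C\tau^{-\delta}\mathcal N\,m(t)$, where
$$m=1+(\|\partial^n\hat U\|/\mathcal N)^{3/4}.$$
In a remainder monomial, we take $k_l=(|\beta_l|-5/4)_+$ for each factor, with one exception. If the total order is $n+1$, we select one factor that is a derivative of $U$ and give it $k_l=(|\beta_l|-2)_+$. We check that $\sum k_l\le\sigma$.

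- If at most one $k_l$ is positive, then $\sum k_l\le n-1-5/4=\sigma$.
- If two are positive and one of them belongs to the selected factor, then $\sum k_l\le n+1-2-5/4=\sigma$.
- Otherwise, two unselected factors have $k_l>0$. The unselected factors have total order at most $n$, so $\sum k_l\le n-5/2$.

There are at most $n+1$ factors, so the monomial has $L^2$ norm $\lesssim\tau^{-(n+1)\delta}m(t)$. Our choice of $\delta$ gives $1-2(n+1)\delta\ge\frac34(1+2\delta)$. Hölder's inequality then yields
$$\int\tau^{1-2(n+1)\delta}m^2\,dt\lesssim\ell+\ell^{1/4}\Big(\mathcal N^{-2}\int\tau^{1+2\delta}\|\partial^n\hat U\|^2dt\Big)^{3/4}\lesssim\ell^{1/4}.$$
This proves the first claim.

For the second, note that (3.3), (3.4), and $E^3_\beta$ are linear in the pair, with coefficients that are smooth functions of $(Y,\partial Y)$. Subtract the identities of Lemma 3.1 for the two solutions. The differences of the coefficients multiply bounded derivatives of $(\bar U,\bar\psi)$, and so contribute $O(|\hat Y|+|\partial\hat Y|)$. The differences of the monomials telescope into terms of two kinds. Those of the first kind are $O(|\hat Y|)$. Those of the second kind are monomials with exactly one hatted factor, to which the estimate above applies. ∎

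**Lemma 4.4 (Tame products).** *Let $\Omega$ be the product of $\Sigma$ with a time interval whose length is bounded below. The periods of $\Sigma$ may be any numbers $\ge1$. Suppose that $\|\partial^lf\|_{L^\infty(\Omega)}\le\Lambda\omega^l$ for $l=0,1,2$, where $\omega\le1$. If $1\le|\beta_l|\le m$ and $\sum|\beta_l|\le m+e$ with $e\in\{0,1,2\}$, where equality holds when $e>0$, then*
$$\Big\|\prod_l\partial^{\beta_l}f\Big\|_{L^2(\Omega)}\le C\omega^e\|f\|_{H^m(\Omega)}.$$

*Proof.* Moser's inequality [M], which holds on $\Omega$ by extension, states that
$$\Big\|\prod_{l=1}^\nu\partial^{\gamma_l}v\Big\|_{L^2}\lesssim\|v\|_{L^\infty}^{\nu-1}\|v\|_{H^s}\qquad\text{when }\sum|\gamma_l|\le s.$$
If $e=0$, take $v=f$. If $e=1$, there are at least two factors, and we take $v=\partial f$. If $e=2$ and there are at least three factors, take $v=\partial f$ again. If $e=2$ and there are exactly two factors, both have order at least $2$, and we take $v=\partial^2f$. ∎

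## 5. Energy estimates

Throughout, $V_\alpha$ and $q_\alpha$ are $L^2$ solutions of equations with $C^1$ coefficients, and $\mu$ is bounded below on $[t_0,T_b]$. Friedrichs' mollification lemma therefore justifies the energy identities. For a weight $\rho=\tau^sw(u)$ with $s\ge1$ and $w>0$, we write
$$\|f\|_\rho^2=\iint\rho\,\frac\mu\tau\,|f|^2.$$
By Lemma 4.1, $\iint\rho|f|^2\le\kappa^{-1}\|f\|^2_\rho$. We use this fact without further mention.

### 5.1. The estimate for the eikonal function

**Lemma 5.1.** *Assume (A1) and (A2). There are $C_0$ and $\ell_0$, depending only on $\mathcal K,\Lambda,\kappa$, such that for $\ell\le\ell_0$,*
$$\|q_\alpha\|_\rho\le C_0\Big\{\frac1s\|V_\alpha\|_\rho+\Big(\int_{t=t_0}\rho\mu q_\alpha^2\Big)^{1/2}+\Big(\iint\rho|E_\alpha^2|^2\Big)^{1/2}\Big\}.$$

*Proof.* Since $Lu=0$, (3.2) gives
$$L(\rho\mu q_\alpha^2)+s\rho\frac\mu\tau q_\alpha^2=\rho(L\mu)q_\alpha^2+2\rho q_\alpha\big(\lambda_U[V_\alpha]+E^2_\alpha\big).$$
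Integrate this identity. The divergence of $L$ is bounded and $L\mu\le C\mu$, so the corresponding terms are at most $C\ell\|q_\alpha\|^2_\rho$ and can be absorbed. Conclude by Cauchy–Schwarz. ∎

### 5.2. The main energy estimate

Let $h(u)$ be smooth, with $h'\ge0$ compactly supported and $h'=1$ on $\mathcal I$.

**Proposition 5.2 (The main a priori estimate).** *Assume (A1)–(A3), and fix $n\geq 3$ and $\delta\in(0,1/8]$. There is a number $K$, depending only on $\mathcal K,\Lambda,\kappa,n,\delta$, with the following property. Suppose that either*

*(i) the family is extremal, or*

*(ii) $K\|h\|_{L^\infty}\le1/2$ and $\nabla_yV_\alpha\in L^2$.*

*Then there are $C$ and $\ell_0$, which may also depend on $h$ and $\kappa'$, such that for $\ell\le\ell_0$,*
$$\mathcal N^2+\mathbb E\le C\big(\ell^{2\delta}\mathcal D^2+\mathcal R^2+\mathbb X\big).$$
*Here $\mathbb X=0$ in case (i), and $\mathbb X=\sum_{|\alpha|=n}\int\tau^{2+2\delta}\|\mu^{1/2}\nabla_yV_\alpha\|^2dt$ in case (ii).*

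*Proof.* **Step 1: The multiplier.** In case (i), take $B=\mathrm{Id}$, and take $w=e^{-Kh}$ if $M\ge0$ and $w=e^{Kh}$ if $M\le0$. In case (ii), take $w=1$ and
$$B=\mathrm{Id}+Kh\,(\Pi_--\Pi_+).$$
Here $\Pi_\pm$ are the spectral projections of $(A^0)^{-1}M$ onto its positive and negative eigenvalues. They are smooth functions of $(U,\nabla_y\phi)$ because $0$ is a simple eigenvalue.

In both cases, $A^0B$ and $MB$ are symmetric and $Br=r$. With $z_\alpha=r\cdot A^0V_\alpha$, we also have
$$V_\alpha\cdot A^0BV_\alpha\ge\max\{z_\alpha^2,\ c|V_\alpha|^2\}.$$
Let $\rho=\tau^{1+2\delta}w$. We take the scalar product of $(\mathcal P+\mathcal C)V_\alpha=E^1_\alpha-S_\alpha$ with $2\rho BV_\alpha$ and integrate by parts. The following terms arise, each multiplied by $\rho$. Their constants do not depend on $K$, $h$, or $\kappa'$.

- The derivative of $\tau^{1+2\delta}$ gives $(1+2\delta)\frac\mu\tau V_\alpha\cdot A^0BV_\alpha$ on the left.
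- The derivative of $h$ gives at least $cKh'|V_\alpha^\perp|^2$ on the left. This follows from the sign of $M$ in case (i), and from $V\cdot M(\Pi_+-\Pi_-)V\gtrsim|V^\perp|^2$ in case (ii).
- By (2.6), the derivatives of the coefficients of $\mathcal P$, together with the term $\mathcal C$, give on the left
$$V_\alpha\cdot\big(2\mathcal C-\partial_a(\mu A^a)-\partial_uM\big)V_\alpha=(L\mu)z_\alpha^2+O\big(|V_\alpha||V_\alpha^\perp|+\mu|V_\alpha|^2\big).$$
- In case (ii), $B-\mathrm{Id}$ contributes further terms. Those coming from $\mu A^0\partial_t$, $M\partial_u$, and $\mathcal C$ are $O(|V_\alpha||V^\perp_\alpha|)$, by (2.7) and $(B-\mathrm{Id})r=0$. We do not integrate the term coming from $\mu A^j\partial_j$ by parts. It is $O(\mu|V_\alpha||\nabla_yV_\alpha|)$.
- By Lemma 3.2, $|BV_\alpha\cdot(E^1_\alpha-S_\alpha)|\lesssim|V^\perp|\Theta+\mu\Theta^2+\Theta R$.

The boundary term at $T_b$ vanishes. Since $\mu(t_0)\ge\kappa\ell$, the boundary terms at $t_0$, here and in Lemma 5.1, are at most $C_h\ell^{2\delta}\mathcal D^2$. We write $C_h$ for constants that may depend on $K$ and $h$.

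**Step 2: Absorbing the errors.** By Lemma 4.1, for small $\ell$,
$$(1+2\delta)\frac\mu\tau V_\alpha\cdot A^0BV_\alpha+(L\mu)z_\alpha^2\ge c\,\delta\,\frac\mu\tau|V_\alpha|^2.$$
For $u\in\mathcal I$, Young's inequality bounds $C|V^\perp|\Theta$ by half of the coercive term $cK\sum|V_\alpha^\perp|^2$, plus $CK^{-1}\frac\mu\tau\Theta^2$. For $u\notin\mathcal I$, (A3) gives $|V^\perp|\Theta\lesssim\frac{\ell}{\kappa'}\frac\mu\tau\Theta^2$. Also $\mu\Theta^2\le\ell\frac\mu\tau\Theta^2$. We apply Young's inequality with parameter $1/K$ to the terms containing $R$ and $\nabla_yV_\alpha$. Summing over $\alpha$, we obtain
$$c\,\delta\sum_\alpha\|V_\alpha\|_\rho^2\le C\Big(\frac1K+\ell+\frac\ell{\kappa'}\Big)\|\Theta\|_\rho^2+C_h\big(\ell^{2\delta}\mathcal D^2+\mathcal R^2+\mathbb X\big).$$
By Lemma 5.1,
$$\|\Theta\|^2_\rho\le C\sum_\alpha\|V_\alpha\|_\rho^2+C_h(\ell^{2\delta}\mathcal D^2+\mathcal R^2).$$
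Choose $K$ large and then $\ell_0$ small. Since $w$ is bounded above and below, we conclude that $\mathbb E\lesssim X^2$, where $X^2:=\ell^{2\delta}\mathcal D^2+\mathcal R^2+\mathbb X$.

**Step 3: Recovering $\mathcal N$.** By (3.1), $\int\tau^{1+2\delta}\|\partial^n\hat U\|^2dt\lesssim\mathbb E$. Integrating in time, using the transport equation (3.4), and applying Cauchy–Schwarz, we get
$$\|\partial^{n-1}\hat U(t)\|+\|\partial^n\hat\phi(t)\|\lesssim\mathcal D+\int_{t_0}^t\big(\|\partial^n\hat U\|+\|R\|\big)\,dt'\lesssim\tau^{-\delta}X.$$
Further integrations in time bound the lower derivatives of $\hat Y$. ∎

## 6. High-order estimates for general families

This section is needed only for Part II. Its purpose is to bound $\mathbb X$. We work with the pair $(U,\psi)$ and assume (A1), (A2), and
$$\|Y\|_{C^2}+\sup_t\|Y\|\le\Lambda.\tag{6.1}$$
A positive function on $\Sigma$ with bounded Hessian satisfies the Glaeser inequality, which follows from Taylor's formula. In our case it reads
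$$|\nabla\mu|\lesssim\mu^{1/2}.\tag{6.2}$$
We assign weights to the derivatives by
$$\theta_u=\tfrac{18}{20},\qquad\theta_j=\tfrac{19}{20},\qquad\theta_t=\tfrac{21}{20},\qquad\langle\alpha\rangle=\sum_i\theta_i\alpha_i.$$
We write $\mathcal D_N$ for the quantity $\mathcal D$ at order $N$.

**Proposition 6.1 (A crude high-order estimate).** *There is $N_1=N_1(\mathcal K,\Lambda,\kappa)$ with the following property. For each $N\ge N_1$ there are $C$ and $\ell_0$ such that $H^N$ solutions with $\ell\le\ell_0$ satisfy*
$$\sum_{|\alpha|=N}\int\tau^{2\langle\alpha\rangle}\|\partial^\alpha(U,\psi)\|^2dt\le C(1+\mathcal D_N^2).$$

*Proof.* We use Section 3 at order $N$. Constants called $C_0$ or $c_0$ do not depend on $N$. Put
$$\rho_\alpha=\tau^{2\langle\alpha\rangle},\qquad\widetilde\Theta^2=\sum_\alpha\rho_\alpha(|V_\alpha|^2+q_\alpha^2),\qquad\mathbb F=\iint\frac\mu\tau\widetilde\Theta^2.$$
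Then
$$\rho_\alpha|\partial^\alpha U|^2\lesssim\widetilde\Theta^2,\qquad\rho_\alpha|\partial^\alpha\psi|^2\lesssim\tau\cdot\frac\mu\tau\widetilde\Theta^2.\tag{6.3}$$
It therefore suffices to prove $\mathbb F\lesssim1+\mathcal D_N^2$.

**Step 1: The remainders.** Let $R_\alpha=|E^1_\alpha|+|E^2_\alpha|+|E^4_{\alpha-e_u}|$, where the last term is omitted if $\alpha_u=0$. We claim that
$$\iint\rho_\alpha R_\alpha^2\lesssim1+\ell^{2/5}\,\mathbb F.\tag{6.4}$$
Divide the time interval into slabs $\Omega=\{\tau_0/2\le\tau\le\tau_0\}$, with $\tau_0=2^{-\nu}\ell$. On each slab, divide the $i$-th coordinate by $\tau_0^{\theta_i}$. Since $\theta_t>1$, the rescaled slab has time length at least $1/2$. By (6.1), Lemma 4.4 applies to $Y$ with $\omega=\tau_0^{\theta_u}$ and $m=N-1$.

Set $\|Y\|_\Omega=\sum_{|\beta|\le N-1}\tau_0^{\langle\beta\rangle}\|\partial^\beta Y\|_{L^2(\Omega)}$. By Lemma 3.1, the monomials in $R_\alpha$ have total multi-index $\alpha+e_b$, $\alpha$, $\alpha-e_u+e_b$, or $\alpha-e_u$. In each of the four cases, Lemma 4.4 gives
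$$\tau_0^{\langle\alpha\rangle}\|R_\alpha\|_{L^2(\Omega)}\lesssim\tau_0^{2\theta_u-\theta_t}\|Y\|_\Omega.$$
Let $\mathbb F_\Omega$ be the part of $\mathbb F$ over $\Omega$. Interpolation on the rescaled slab and (6.3) give
$$\|Y\|_\Omega\lesssim\|Y\|_{L^2(\Omega)}+\tau_0^{1/2-\theta_t}\,\mathbb F_\Omega^{1/2}.$$
Since $2\theta_u-2\theta_t+\frac12=\frac15$, squaring and summing over the slabs proves (6.4).

**Step 2: The commutator.** We estimate the terms $\alpha_i(\partial_i\mathbb A^b)\partial_b\partial^{\alpha-e_i}U$ of $S_\alpha$. After multiplication by $\rho_\alpha V_\alpha$, such a term is $O(|\partial_i\mathbb A^b|\,\tau^{\theta_i-\theta_b}\widetilde\Theta^2)$. Call a term *negligible* if it is $O(\ell^{1/20}\frac\mu\tau\widetilde\Theta^2)$.

All terms with $\theta_i>\theta_b$ are negligible. So are the terms with $i\ne t$ and $b\ne u$. Indeed, for these, (6.2) gives $|\partial_i\mathbb A^b|\lesssim\mu^{1/2}\lesssim\tau^{1/2}\frac\mu\tau$, while $\theta_i-\theta_b\ge-\frac3{20}$. Two terms remain.

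If $i=b=t$, the part containing $\mu\,\partial_tA^0$ is negligible. By (3.1) and Lemma 4.1, the other part satisfies
$$-2\alpha_t(\partial_t\mu)\,V_\alpha\cdot A^0\partial^\alpha U\le2\alpha_t(1+C\tau^{1/8})\frac\mu\tau V_\alpha\cdot A^0V_\alpha+C_0N|V_\alpha||q_\alpha|.$$

If $i=b=u$, then (3.1) and (2.7) give
$$\alpha_u|V_\alpha\cdot(\partial_uM)\partial^\alpha U|\le C_0N|V_\alpha|\big(|V_\alpha^\perp|+|q_\alpha|\big).$$
Here $\alpha_u\ge1$, so $M\partial^\alpha U=E^4_{\alpha-e_u}-\mu A^a\partial_a\partial^{\alpha-e_u}U$. By (3.1),
$$\tau^{\langle\alpha\rangle}|V_\alpha^\perp|\lesssim\mu\tau^{-3/20}\widetilde\Theta+\tau^{\langle\alpha\rangle}R_\alpha.$$
The first term on the right makes a negligible contribution.

**Step 3: Conclusion.** Take the scalar product of $(\mathcal P+\mathcal C)V_\alpha=E^1_\alpha-S_\alpha$ with $2\rho_\alpha V_\alpha$ and integrate. The weight produces $2\langle\alpha\rangle\frac\mu\tau V_\alpha\cdot A^0V_\alpha$, and $\langle\alpha\rangle-\alpha_t\ge N/20$. The derivatives of the coefficients of $\mathcal P$, and the term $\mathcal C$, cost at most $C_0|V_\alpha|^2$. By Step 2,
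$$(c_0N-C_0)\|V_\alpha\|^2_{\rho_\alpha}\le C_0N\|V_\alpha\|_{\rho_\alpha}\|q_\alpha\|_{\rho_\alpha}+C\ell^{1/20}\mathbb F+C\mathcal D_N^2+C\|V_\alpha\|_{\rho_\alpha}\Big(\iint\rho_\alpha R_\alpha^2\Big)^{1/2}.$$
Now apply Lemma 5.1 with $s=2\langle\alpha\rangle\ge N$. The factor $1/s$ cancels the factor $N$ in the first term on the right. For $N\geq N_1$, summing over $\alpha$ and using (6.4) gives
$$\mathbb F\lesssim1+\mathcal D_N^2+\ell^{1/20}\mathbb F.$$
Take $\ell_0$ small. ∎

**Corollary 6.2 (Recovery of the lost derivative).** *If $N\ge\max\{N_1,\,43n+59\}$ and $\ell$ is small, then the order-$n$ quantities satisfy*
$$\mathbb X\lesssim\ell^{1/20}\,\mathbb E+\ell\,(1+\mathcal D_N^2).$$

*Proof.* Let $\gamma=39/40$ and $m=N-n$. By (6.2) and $\mu\ge\kappa\tau$, the values of $\mu$ on a segment of length about $\tau^\gamma$ are comparable. One-dimensional interpolation on such segments gives
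$$\|\mu^{\pm1/2}\partial_jf\|\lesssim\tau^{-\gamma}\|\mu^{\pm1/2}f\|+\tau^{\gamma(m-1)-1/2}\|\partial_j^mf\|.$$
We apply this to $\partial^\alpha U$ with the sign $+$, and to $\partial^\alpha\psi$ with the sign $-$. Since $|G|\lesssim\mu^{-1}$ and $|\nabla_yG|\lesssim\tau^{-1/2}\mu^{-1}$, we obtain
$$\|\mu^{1/2}\nabla_yV_\alpha\|\lesssim\tau^{-\gamma}\|\mu^{1/2}\Theta\|+\tau^{\gamma(m-1)-1/2}\sum_j\|\partial_j^m\partial^\alpha(U,\psi)\|.$$
The first term contributes $\ell^{1/20}\mathbb E$ to $\mathbb X$. Since $m\ge42n+59$, we have
$$\gamma(m-1)-\tfrac12\ge\tfrac{21}{20}n+\tfrac{19}{20}m\ge\langle\alpha+me_j\rangle.$$
Proposition 6.1 therefore bounds the contribution of the second term. ∎

## 7. The stable shock formation theorem

**Theorem 7.1 (Stable shock formation).** *Let $(\bar U,\bar\phi)$ form a smooth shock at time $\bar T$. Let $n\ge\lfloor d/2\rfloor+3$ be an integer, and let $k=n-\lfloor d/2\rfloor-2$. Denote by $(U,\phi)$ the solution with data $U_0$ and the same $\phi_0$.*

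***I) Extremal families.*** *If the family is extremal, there are $\epsilon_0,C>0$ with the following property. Whenever $\epsilon=\|U_0-\bar U_0\|_{H^n}\le\epsilon_0$, the solution forms a $C^k$ shock at a time $T$, and*
$$|T-\bar T|+\|Y-\bar Y\|_{C^k([0,\min\{T,\bar T\}]\times\Sigma)}\le C\epsilon.\tag{7.1}$$
*For every $\delta>0$,*
$$\sup_{t<T}\,(T-t)^\delta|Y(t)|_{n-1}+\int_0^T(T-t)^{1+2\delta}\|\partial^nU\|^2dt<\infty.\tag{7.2}$$
*If $k\ge2$ and $U_0\in H^\infty$, then the shock is smooth. Thus forming a smooth shock is an open condition on $H^\infty$ data, with respect to the $H^{\lfloor d/2\rfloor+4}$ norm.*

***II) General families.*** *Suppose that the family is any simple one, that the shock of $\bar U$ is thin, and that $k\ge2$. Then there are $N$ and $\epsilon_0>0$ with the following property. Whenever $\|U_0-\bar U_0\|_{H^N}\le\epsilon_0$, the solution forms a $C^k$ shock at a time $T$. Moreover, $T\to\bar T$ as $U_0\to\bar U_0$ in $H^N$.*

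***III) Thinness cannot be dropped.*** *There are a system (1.2) on $\mathbb R\times\mathbb T^{d-1}$ and a smooth shock of a simple non-extremal family with the following property. There exist data arbitrarily close to those of the shock in every $H^N$ whose solutions are smooth before time $\bar T$ and unbounded as $t\uparrow\bar T$.*

*Proof.* Part III is proved in Appendix B. We prove I and II together.

**Step 1: The choice of constants.** Let $\delta=1/(8n+16)$. We choose the following in order.

1. Let $\mathcal K\subset\mathcal V$ be a compact neighborhood of the range of $(\bar U,\nabla_y\bar\phi)$, and let $D=1+\sup_t(|\bar Y|_{n-1}+\|\partial^n\bar U\|)$.
2. Choose $\kappa$ so that, at time $\bar T$, $\bar\mu\le2\kappa$ implies $\bar L\bar\mu\le-2\kappa$. This is possible because $\bar\mu\to1$ at infinity and $\bar L\bar\mu<0$ on the compact set $\bar{\mathcal Z}$.
3. Let $\Lambda$ be the bound that Lemma 4.2 provides when $\mathcal D\le D$ and $\mathcal N\le1$. Let $K$ be given by Proposition 5.2.
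4. Let $\mathcal I$ be a bounded open neighborhood of the projection of $\bar{\mathcal Z}$ onto the $u$-axis, and choose $h$ accordingly. In Part II this projection is compact and has measure zero, so we can arrange $\|h\|_{L^\infty}\le1/(2K)$. Choose $\kappa'$ so that $\bar\mu(\bar T)\ge2\kappa'$ for $u\notin\mathcal I$.
5. In Part II, fix $N$ as in Corollary 6.2, and let $D_N=1+\sup_t(|\bar Y|_{N-1}+\|\partial^N\bar U\|)$.
6. Let $\ell_0$ be small in terms of all the preceding quantities.

Now choose $t_0\in(\bar T-\ell_0,\bar T)$ close to $\bar T$, and then choose $\epsilon_0$ small. By Lemma 2.2(b), we can ensure that $T_*>t_0$, that $\mathcal D\le D$, that $\mathcal D_N\le D_N$ in Part II, and that
$$\sum_{l\le1}\|\partial^lY(t_0)-\partial^l\bar Y(\bar T)\|_{L^\infty}\le\tfrac12\kappa\ell_0.\tag{7.3}$$

**Step 2: The bootstrap argument.** Let $t_0<T_b<T_*$ with $T_b\le t_0+\ell_0$, and suppose that $\mathcal N[U,\psi]\le1$. By Lemma 4.2 and (7.3), the functions $Y$ and $\partial Y$ on $[t_0,T_b]$ differ from $\bar Y(\bar T)$ and $\partial\bar Y(\bar T)$ by $O(\ell_0^{1/8})$. Hence (A1)–(A3) hold, and so does (6.1) in Part II.

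In Part I, Proposition 5.2 and Lemma 4.3 give
$$\mathcal N^2\le C(\ell_0^{2\delta}D^2+\ell_0^{1/4}).$$
In Part II, we also use Corollary 6.2. Its first term is absorbed into $\mathbb E$, and its second adds $C\ell_0(1+D_N^2)$ to the right side. In both cases $\mathcal N\le1/2$.

The norm $\mathcal N$ is continuous in $T_b$ and tends to $0$ as $T_b\downarrow t_0$. Therefore $\mathcal N\le1/2$ for every such $T_b$.

**Step 3: The shock forms.** By Lemma 4.1 and (7.3),
$$\kappa(T_b-t_0)\le\inf\mu(t_0)\le\tfrac12\kappa\ell_0.$$
Hence $T:=T_*\le t_0+\ell_0/2$. The bounds in Lemma 4.2 are uniform in $T_b$. Thus $Y$ extends to time $T$ in $C^k$ and in $C_tH^{n-5/4}$, and in particular it decays at infinity. By Lemma 2.2(a), $\inf\mu=0$, so $\mu(T,\cdot)$ has a zero. At each zero, (A2) gives $\partial_t\mu=L\mu\le-\kappa$.

We have shown that a $C^k$ shock forms and that $|T-\bar T|\le\ell_0$. Since $\ell_0$ can be taken arbitrarily small, Part II is proved. For the rest of the proof the family is extremal.

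**Step 4: Proof of (7.1).** Apply Proposition 5.2 to the pair $(U-\bar U,\phi-\bar\phi)$, with $T_b<\min\{T,\bar T\}$. Lemmas 2.2(b) and 4.3 give
$$\mathcal N\le C\epsilon+C'\ell_0^{1/8}\mathcal N,$$
where $C'$ does not depend on $t_0$ or $\ell_0$. Hence $\mathcal N\lesssim\epsilon$. Lemmas 4.2 and 2.2(b) now bound $Y-\bar Y$ in $C^k$.

If $T<\bar T$, evaluate at a zero of $\mu(T,\cdot)$. Lemma 4.1, applied to the background, gives $\kappa(\bar T-T)\le\bar\mu\le C\epsilon$. If $T>\bar T$, exchange the roles of the two solutions.

**Step 5: Proof of (7.2).** It suffices to take $\delta\le1/8$. The quantity $\mathcal R$ does not involve $\delta$, and it is bounded uniformly in $T_b$ by Step 2 and Lemma 4.3. Apply Proposition 5.2 with the given $\delta$ and an initial time close enough to $T$. Then let $T_b\uparrow T$.

**Step 6: Higher regularity.** Let $k\ge2$ and $U_0\in H^\infty$. By Lemma 2.2(a), the solution lies in $H^m$ on $[0,T)$ for every $m$. Fix $m>n$, and apply Proposition 5.2 at order $m$ with $\delta=1/8$ and an initial time $t_1$ close to $T$. Since $Y$ is bounded in $C^2$, Lemma 4.4 with $\omega=1$ gives
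$$\mathcal R\lesssim\ell^{1/2}\|Y\|_{H^{m-1}([0,T_b]\times\Sigma)}\lesssim\ell^{1/2}\big(\|Y\|_{H^{m-1}([0,t_1]\times\Sigma)}+\mathcal N\big).$$
The constants do not depend on $t_1$, so the term $\ell^{1/2}\mathcal N$ can be absorbed. Hence $|Y|_{m-1}\lesssim(T-t)^{-1/8}$. One integration in time shows that $|Y|_{m-2}$ is bounded. ∎

## Appendix A. Simple waves and the wave equations

In both appendices, $\Sigma=\mathbb R\times\mathbb T^{d-1}$ and $\phi_0=u$.

**Lemma A.1 (Simple waves of any amplitude).** *Let $\Gamma$ be a smooth curve with $\Gamma(0)=0$, $(\Gamma,0)\in\mathcal V$, $F(\Gamma)=0$, and $\Gamma'$ parallel to $r(\Gamma,0)$. Let $\sigma\in C_c^\infty(\mathbb R)$ take values in the domain of $\Gamma$, and suppose that $\bar\lambda(u)=\lambda(\Gamma(\sigma(u)),0)$ is not constant. Then*
$$\bar U=\Gamma(\sigma(u)),\qquad\bar\phi=u+t\bar\lambda(u)$$
*forms a smooth shock at $\bar T=1/\max(-\bar\lambda')$. The shock is thin exactly when the set where this maximum is attained has measure zero.*

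*Proof.* We have $\partial_a\bar U=0$ and $M\partial_u\bar U=0$, so (2.1) and (2.2) hold. Moreover, $\bar\mu=1+t\bar\lambda'$. Since $\bar\lambda$ has compact support and is not constant, $\max(-\bar\lambda')>0$. ∎

Now let $g(\Psi)$ be a smooth Lorentzian metric, defined for $\Psi$ in an open interval containing $0$. As in the hyperbolicity condition of [SHLW], assume that $g_{00}<0$ and that the spatial part of $g$ is positive definite. From here on, Latin indices range over $1,\dots,d$, and derivatives are Cartesian.

Put $\mathfrak g^{\alpha\beta}=|\det g|^{1/2}(g^{-1})^{\alpha\beta}$. Then $\mathfrak g^{00}<0$ and $(\mathfrak g^{ij})$ is positive definite. Let $c(\Psi)$ be the positive root of $\mathfrak g^{00}c^2-2\mathfrak g^{01}c+\mathfrak g^{11}=0$.

**Corollary A.2 (The covariant wave equation).** *Let $\sigma\in C_c^\infty(\mathbb R)$ take values in the given interval, with $c\circ\sigma$ not constant. Let $\bar\Psi$ be the simple wave defined by $\bar\Psi=\sigma(u)$ and $x^1=u+t\,c(\sigma(u))$. Let $n\ge\lfloor d/2\rfloor+3$.*

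*If $\epsilon$ is small, then every solution of $\Box_{g(\Psi)}\Psi=0$ with data $\epsilon$-close to those of $\bar\Psi$ in $H^n\times H^{n-1}$ forms a shock at the time*
$$T=\frac1{\max(-(c\circ\sigma)')}+O(\epsilon).$$
*The conclusions of Theorem 7.1(I) hold for $\Psi$, and $\partial_1\Psi$ blows up like $1/\mu$ precisely on $\mathcal Z$.*

*Proof.* Let $(\mathfrak k_{ij})$ be the inverse of $(\mathfrak g^{ij})$. Consider the symmetric hyperbolic system for $U=(\Psi,v,f)$ given by
$$-\mathfrak g^{00}\partial_t\Psi-2\mathfrak g^{0j}\partial_j\Psi+\partial_jv^j=f,\qquad\mathfrak k_{ij}\partial_tv^j+\partial_i\Psi=0,\qquad\partial_tf=0.$$
Differentiate the first equation in $t$, and use $\partial_t(\mathfrak g^{0j}\partial_j\Psi)=\partial_j(\mathfrak g^{0j}\partial_t\Psi)$. This gives $\partial_\alpha(\mathfrak g^{\alpha\beta}\partial_\beta\Psi)=0$, which is the wave equation.

In each direction, the speeds of the system are $0$ and the two roots of the null condition for $g$. These roots have opposite signs, so the positive one is simple and extremal. Its eigenvector has a non-zero $\Psi$-component. The wave $\bar\Psi$ lifts to a simple wave as in Lemma A.1, with
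$$\bar v^i=\int_0^{\bar\Psi}\frac{\mathfrak g^{i1}(s)}{c(s)}\,ds,\qquad\bar f=0.$$

For perturbed data, set $\Xi=\mathfrak g^{00}\partial_t\Psi+2\mathfrak g^{0j}\partial_j\Psi$ at $t=0$. Define
$$f|_{t=0}=-(1-\Delta)^{-1}(\Xi-\bar\Xi),\qquad v|_{t=0}=\bar v+\nabla f.$$
Then $\operatorname{div}v-f=\Xi$ at $t=0$, so the system reproduces the prescribed value of $\partial_t\Psi$. Also $\|U_0-\bar U_0\|_{H^n}\lesssim\epsilon$, and Theorem 7.1(I) applies. By (2.3) and (2.4), on $\mathcal Z$ the vector $W$ is a non-zero multiple of $r$. Hence $\partial_u\Psi\ne0$ there. ∎

For the second equation in (1.1), take $U_\alpha=\partial_\alpha\Phi$ and use the symmetric system
$$-(g^{-1})^{00}\partial_tU_0-2(g^{-1})^{0j}\partial_jU_0-(g^{-1})^{ij}\partial_iU_j=0,\qquad(g^{-1})^{ij}(\partial_tU_j-\partial_jU_0)=0.$$
Its speeds are again $0$ and the two roots of the null condition. Thus Theorem 7.1(I) applies to perturbations of $\partial\Phi$ in $H^n$.

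## Appendix B. An unstable shock of a non-extremal family

We prove Theorem 7.1(III). Write $x=x^1$, set $\mathsf k=10e^8$, and consider
$$\sigma_t+\sigma\sigma_x=0,\qquad a_t+3a_x+\mathsf k\,b\,\sigma_x=0,\qquad b_t-3b_x+\mathsf k\,a\,\sigma_x=0$$
on $\mathcal O=\{|\sigma|<3\}\times\mathbb R^2$. The speeds $-3<\sigma<3$ are distinct. Let $\mathsf L$ be the matrix whose rows are the left eigenvectors
$$(1,0,0),\qquad\Big(\frac{\mathsf kb}{3-\sigma},1,0\Big),\qquad\Big(-\frac{\mathsf ka}{3+\sigma},0,1\Big).$$
Multiplication by $\mathsf L^{T}\mathsf L$ puts the system in the form (1.2).

Choose $\sigma_0\in C_c^\infty(\mathbb R)$ with $|\sigma_0|\le2$ and $\sigma_0'\ge-1$, such that $\sigma_0=-x$ on $[-1,1]$ and $\sigma_0'\le0$ on $[-10,10]$. By Lemma A.1, the solution with data $(\sigma_0,0,0)$ forms a smooth shock of the middle family at $\bar T=1$. This shock is not thin.

Perturb the data by setting $a=b=\epsilon\chi$ at $t=0$, where $0\le\chi\in C_c^\infty((-1,1))$ and $\chi\not\equiv0$. The function $\sigma$ is unchanged, and $(a,b)$ solves a linear system, so the solution is smooth for $t<1$. The support of $(a,b)$ stays in $\{|x|\le4\}$, where $\sigma_x\le0$. Integration along characteristics therefore shows that $a,b\ge0$.

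Let $\tau=1-t$ and $\xi=x/\tau$. For $|\xi|\le1$ we have $\sigma_x=-1/\tau$. Define
$$\chi_\pm(\xi)=(1\mp\xi)e^{\pm4\xi},\qquad m(t)=\int_{-\tau}^\tau(a\chi_++b\chi_-)\,dx.$$
When we differentiate $m$, the outflow boundary terms vanish because $\chi_\pm(\pm1)=0$. The inflow boundary terms are non-negative. Hence
$$\tau m'\ge\int_{-\tau}^\tau\Big\{a\big[(3+\xi)\chi_+'+\mathsf k\chi_-\big]+b\big[-(3-\xi)\chi_-'+\mathsf k\chi_+\big]\Big\}dx.$$
We claim that the first bracket is at least $6\chi_+$. For $\xi\le0$, this follows from $\chi_+'\ge3\chi_+$. For $\xi\ge0$, it follows from
$$(3+\xi)\chi_+'\ge-4e^4,\qquad\chi_-\ge e^{-4},\qquad\chi_+\le e^4.$$
By symmetry, the second bracket is at least $6\chi_-$. Thus $m'\ge6m/\tau$, and so $m(t)\ge m(0)\tau^{-6}$. It follows that
$$\sup_x\,(a+b)\gtrsim\epsilon\,(1-t)^{-7}$$
for every $\epsilon>0$. The perturbed solution is unbounded, so it does not form a shock. ∎
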